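\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\RP{\mathbb{RP}}
\newcommand\del{\partial}
\newcommand\eps{\varepsilon}
\newcommand{\an}[1]{\langle{#1}\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Ricci curvature and highly connected manifolds without parallelisability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for each $d$ and all sufficiently large odd $j$, every closed $(2j{-}d)$-connected manifold of dimension $4j{+}1$ has a metric of positive Ricci curvature, up to connected sum with a homotopy sphere. For large even $j$ the same holds if the manifold is spin bordant to a homotopy sphere. No parallelisability is assumed. The main step is that a $k$-connected $n$-manifold which bounds a $k$-connected manifold has positive Ricci curvature whenever $11k\ge 5n+13$. The proof rests on a Ricci positive surgery theorem for families of linked spheres.
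\end{abstract}

\section{Introduction}

A closed manifold of dimension $2s$ or $2s{+}1$ is called highly connected if it is $(s{-}1)$-connected, and a manifold is $l$-parallelisable if its tangent bundle is trivial over an $l$-skeleton. Manifolds will be smooth and, apart from some Euclidean models, compact. Those denoted by $M$ are closed. Our starting point is the following result of Crowley and Wraith, in which $2$-positive Ricci curvature means that any two eigenvalues of the Ricci tensor have positive sum.

\begin{theorem}[\cite{CW2}]\label{thm:CW}
If $j\ge2$ and $M^{4j+1}$ is $(2j{-}1)$-connected and $2j$-parallelisable, then $M\sharp\Sigma$ has a metric of $2$-positive Ricci curvature for some homotopy sphere $\Sigma$.
\end{theorem}

The same authors had obtained positive Ricci curvature when the homology is torsion-free, and also for the analogous manifolds of dimension $4j{-}1$ \cite{CW1}. That work uses plumbing and the Ricci positive surgery of Sha--Yang and Wraith \cite{SY,Wr}, which Reiser has since generalised \cite{Re}. Reiser and Tripaldi \cite{RT} treat highly connected $(4j{+}1)$-manifolds with torsion under the weaker condition of positive Bakry--\'Emery Ricci curvature.

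The role of parallelisability in \cite{CW1,CW2} is to ensure that $M\sharp\Sigma$ bounds a disc with handles of the middle index attached. Without this hypothesis there is no such coboundary. One then has to deal with handles of several indices, which link and run over one another and which carry a non-trivial tangent bundle. Our main result weakens both hypotheses of Theorem \ref{thm:CW} and strengthens its conclusion.

\begin{theorem}\label{thm:main}
For each $d\ge1$ there is a $j_0$ with the following property. Let $j\ge j_0$ and let $M^{4j+1}$ be $(2j{-}d)$-connected. If $j$ is even, assume that $M$ is spin bordant to a homotopy sphere. Then there is a homotopy sphere $\Sigma$ such that $M\sharp\Sigma$ has a metric of positive Ricci curvature.
\end{theorem}

The manifolds of Theorem \ref{thm:CW} satisfy the bordism condition, by \cite[Theorem 7.1]{CW1}. Crowley and Wraith conjectured that a highly connected manifold with positive scalar curvature and vanishing Witten genus has positive Ricci curvature up to a homotopy sphere \cite[Conjecture 1.2]{CW1}. Theorem \ref{thm:main} proves this in all large dimensions congruent to $5$ modulo $8$.

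We deduce Theorem \ref{thm:main} from a bordism calculation and the next result. It applies in even as well as odd dimensions, and involves no homotopy sphere.

\begin{theorem}\label{thm:bdry}
Let $M^n$ be $k$-connected, where $11k\ge5n+13$. If $M$ bounds a $k$-connected manifold, then $M$ has a metric of positive Ricci curvature.
\end{theorem}

This in turn comes from a statement about handlebodies.

\begin{theorem}\label{thm:handle}
Let $V^m$ be obtained from a disc by attaching handles with indices between $c$ and $m-c$, and put $e=m-2c\ge0$. Suppose that $c\ge2e+5$ and that $TV$ is stably isomorphic to a bundle of rank $c-e-2$. Then $\del V$ has a metric of positive Ricci curvature.
\end{theorem}

\begin{corollary}\label{cor:CW}
For every $j\ge2$, Theorem \ref{thm:CW} holds with positive Ricci curvature in place of $2$-positive Ricci curvature.
\end{corollary}

To prove Theorem \ref{thm:handle} we replace the handles of $V$ by one family of handles, parametrised by a manifold with boundary. The attaching spheres occur in linked pairs, and the two members of a pair may be interchanged as the parameter varies. We then perform surgery on the whole family at once. The parameter manifold needs no curvature hypothesis.

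Several ideas are taken from earlier work. Warping a small sphere factor to pay for changes in the base goes back to \cite{SY}. It is formalised in \cite{Lo}, and is used for local modifications in \cite{HNW,RT}. We use Perelman's gluing theorem \cite{Pe} and necks of the kind found in \cite{Bu}. Changing the connection on a product of spheres in order to twist a surgery occurs in \cite{Wr,BNS}. The bordism calculation follows the approach to $MO\an{k}$ in \cite{St,BHS}, and Lemma \ref{lem:rank} is a version for complexes of a theorem of Barratt and Mahowald \cite{BM}.

Our results fall short of answering the following.

\begin{question}
Does every highly connected $(4j{+}1)$-manifold with positive scalar curvature have positive Ricci curvature?
\end{question}

We do not remove the homotopy sphere, which in general cannot be removed without the scalar curvature hypothesis \cite{Hi}. Our metrics live on spin boundaries, so the method cannot dispense with the bordism condition for even $j$. We give no explicit value for $j_0$, and do not claim that the ratio $5/11$ is optimal.

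The paper is organised as follows. In \S2 we find coboundaries and study their tangent bundles. In \S3 we describe handlebodies by families of linked spheres. In \S4 we construct metrics on the complement of such a family, and in \S5 we carry out the surgery and prove the results above. The curvature formulas we use are collected in an Appendix.

\section{$(2j{-}d)$-connected $(4j{+}1)$-manifolds}

\subsection{Coboundaries}

In this subsection we identify a based space with its suspension spectrum. Let $b_k$ be the $(k{-}1)$-connected cover of $KO$, so that $BO\an{k}=\Omega^\infty b_k$. Put $G_k=\Omega BO\an{k}$, and let $\overline M_k=MO\an{k}/S$ be the cofibre of the unit. We write $D_2Y=(Y\wedge Y)_{hC_2}$.

\begin{proposition}\label{prop:bordism}
Given $d\ge1$ there is a $D\ge d$ such that the following holds for all large $j$ and $n=4j+1$. An element of $\pi_n\overline M_{2j-d}$ maps to zero in $\pi_n\overline M_{2j-D}$ if $j$ is odd, or if it maps to zero in $\pi_n(MSpin/S)$.
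\end{proposition}

We recall two groups of facts. First, in degrees below $3k-5$ there are cofibre sequences, natural in $k$,
\begin{equation}\label{eq:cof}
\Sigma G_k\to\overline M_k\xrightarrow{\Delta}b_k\wedge b_k,\qquad
\Sigma D_2(\Sigma^{-1}b_k)\to\Sigma G_k\to b_k .
\end{equation}
They come from the bar filtration of $MO\an{k}=S_{hG_k}$ and from the Goodwillie tower of $\Sigma^\infty\Omega^\infty$; see \cite{BHS,AK}. Here $\Delta$ is the reduced Thom diagonal into $MO\an{k}\wedge BO\an{k}\wedge BO\an{k}$, which agrees with $b_k\wedge b_k$ in this range. Up to signs, the connecting map $\delta$ of the first sequence is the suspension of the sum of two maps $G_k\wedge G_k\to G_k$: the Hopf construction, and $1\wedge J$, where $J\colon G_k\to S$.

Let $H\colon G_k\wedge G_k\to D_2(\Sigma^{-1}b_k)\to G_k$ be the natural map, $\kappa\colon G_k\to G_k\wedge G_k$ the reduced diagonal, and $T$ the interchange of factors. In degrees within a bounded distance of $2k$, with $k$ large, we have up to signs
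\begin{equation}\label{eq:norm}
\kappa H=1+T,\qquad \kappa\delta=1+T.
\end{equation}
The first identity holds because $\kappa$ restricts to the transfer on $D_2$ \cite{AK}. For the second, we may replace both factors of $G_k\wedge G_k$ by a low skeleton. This is a suspension, so its reduced diagonal is null. The Hopf construction then contributes $1+T$, and $1\wedge J$ contributes zero.

Secondly, by \cite{AHS} we have $\pi_q(KO\wedge KO)=KO_q\otimes A$. Here $A$ consists of the even rational Laurent polynomials $f(w)$ with $f(l)\in\Z[1/l]$ for all integers $l\neq0$. The product on $KO$ is evaluation at $1$, and $T$ sends $f(w)$ to $f(1/w)$, up to a power of $w^2$ depending on $q$.

Evaluation identifies $A/2$ with the locally constant $\Z/2$-valued functions on $\Z_2^\times/\{\pm1\}\cong\Z_2$. Injectivity is immediate, and surjectivity holds because odd multiples of the polynomials $\binom{(w^2-1)/8}{i}$ lie in $A$ and separate points. In particular $w^2=1$ in $A/2$. Let $I\subset A$ be the kernel of evaluation at $1$. Inversion fixes only the identity of $\Z_2^\times/\{\pm1\}$, so $I/2$ is a free $\Z/2[C_2]$-module. As $I$ is torsion-free, it follows that
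\begin{equation}\label{eq:acyclic}
H_p(C_2;KO_q\otimes I)=0\quad\text{for }p>0,
\end{equation}
and the same is true if the action is twisted by a sign.

\begin{proof}[Proof of Proposition \ref{prop:bordism}]
Suppose not. Then there are $j_i\to\infty$, all congruent modulo $4$, and elements $z_i\in\pi_{n_i}\overline M_{2j_i-d}$ which satisfy the hypothesis and survive to $\overline M_{2j_i-d-i}$. Here $n_i=4j_i+1$, and we write $n$ for its residue modulo $8$. Fix a non-principal ultrafilter $\mathcal U$. For a system of spectra $F_k\to F_{k-1}$ put
$$L_qF=\operatorname*{colim}_{D\to\infty}\ \prod\nolimits_{\mathcal U}\pi_{n_i+q}F_{2j_i-D},$$
where $\prod_{\mathcal U}$ denotes the ultraproduct. This turns (\ref{eq:cof}) into long exact sequences, and the $z_i$ define an element $z\neq0$ of $L_0\overline M$.

If for each $D$ the groups in the ultraproduct are finite and independent of $i$, then passing to the ultraproduct has no effect. Bott periodicity therefore gives
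$$L_0b=KO_n,\qquad L_q(b\wedge b)=KO_{n+q}\otimes A\quad(q=0,1).$$
The product $b_k\wedge b_k\to b_{2k}$ is $C_2$-equivariant for the trivial action on the target. Let $I_k$ be its fibre, and let $\sigma$ be the sign representation. We obtain a cofibre sequence
$$(I_k\wedge S^{-\sigma})_{hC_2}\to\Sigma D_2(\Sigma^{-1}b_k)\to b_{2k}\wedge\RP_{-1}^\infty .$$
Consider the homotopy orbit spectral sequence of the first term. For fixed $D$ it has finitely many terms in total degree $n_i$. They are finite, and independent of $i$ by periodicity. By (\ref{eq:acyclic}), those of positive filtration vanish in the colimit. Hence the subgroup $B_0=H(KO_{n+1}\otimes I)$ of $B=L_0(\Sigma G)$ has index at most $|KO_n|\cdot|KO_n(\RP_{-1}^\infty)|$.

In the exact sequence
$$KO_{n+1}(\RP^\infty_+)\to KO_{n+1}\to KO_n(\RP_{-1}^\infty)\to KO_n(\RP^\infty_+)\to KO_n$$
the outer maps are transfers. If $j_i$ is odd then $n=5$, and $KO_5$, $KO_6$ and $KO_5(\RP^\infty_+)$ vanish. Thus $B=0=L_0(b\wedge b)$, so $L_0\overline M=0$, a contradiction.

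Now let $n=1$. Both transfers are onto, since $\eta$ is the transfer of the bottom cell of $\RP^\infty$, and $KO_1(\RP^\infty_+)=(\Z/2)^2$. So $[B:B_0]\le4$. The map $H$ factors through coinvariants and $I/2$ is free, so (\ref{eq:norm}) shows that $\kappa$ is injective on $B_0$ and that $\kappa(\operatorname{im}\delta)\supset\kappa(B_0)$. Therefore $\ker\Delta=B/\operatorname{im}\delta$ has order at most
$$|\ker\kappa|\cdot[\kappa B:\kappa B_0]=[B:B_0]\le4.$$

Let $\xi$ denote the reduced tangent bundle. Write $\an{\xi}$ and $\an{\lambda^2\xi}$ for the $KO$-characteristic numbers given by the Atiyah--Bott--Shapiro orientation. They are defined on $\pi_*(MSpin/S)$. So is $\Delta$, viewed as a map to $\pi_*(KO\wedge KO)$, by means of $MSpin\wedge KO\wedge KO\to KO\wedge KO$. Thus $z\in\ker\Delta$, and both numbers vanish on $z$. We reach a contradiction once we show that the two numbers map $\ker\Delta$ onto $(\Z/2)^2$.

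The generator of $\pi_{n_i}BO$ gives an element of $\ker\Delta$. Its numbers are $(1,0)$, since it is $\eta$ times a Bott class, on which $\lambda^2$ acts by an even integer.

For a second element, write $n_i-1=p+p'$ with $p,p'$ divisible by $8$ and $|p-p'|\le8$. Plumb two disc bundles over $S^p$ and $S^{p'}$ which have nowhere zero sections and represent Bott classes; these exist by \cite{BM}. The boundary is a homotopy sphere, and framing it gives a class $P$ of degree $n_i-1$. The Chern character shows that $\Delta P=\pm(w^{p/2}+w^{p'/2})$. This lies in $2A$, so $\eta P\in\ker\Delta$.

On $P$ we have $\an{\xi^2}=\pm2$ and
$$\an{\xi}=u+v+v'\in\Z,\qquad\an{\psi^2\xi}=2^{(p+p')/2}u+2^{p'/2}v+2^{p/2}v'.$$
Here $u$ is the top component of the Chern character. The terms $v=\pm B_{p/2}/p$ and $v'=\pm B_{p'/2}/p'$ come from the $\hat A$-class, and the Bernoulli numbers in them have $2$-adic valuation $-1$. So for large $i$ the number $\an{\psi^2\xi}$ is divisible by $4$, and $\an{\lambda^2\xi}=\frac12\an{\xi^2-\psi^2\xi}$ is odd. The second number is therefore non-zero on $\eta P$, as required.
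\end{proof}

\subsection{Tangent bundles}

\begin{lemma}\label{lem:rank}
Let $X$ be a finite complex with one vertex and all other cells in dimensions $c,\dots,c+e$. If $c\ge5e+19$, then every stable vector bundle over $X$ is represented by a bundle of rank $c-e-2$.
\end{lemma}

\begin{proof}
Put $x=c+e$, and let $q$ be the odd member of $\{c-e-3,c-e-2\}$. Write $X\simeq\Sigma X'$ with $\dim X'=x-1$. We must show that every composite $X'\to O\to O/O(q)$ is null. Since $x\le2q-2$, we may replace $O/O(q)$ by $\RP_q^\infty$ and work stably. The stable homotopy groups of $\RP_q^\infty$ are finite $2$-groups, so we may also localise at $2$.

Let $O\an{i}$ be the $(i{-}1)$-connected cover of $O$, and suppose that $\pi_iO\neq0$. By \cite{Sg}, its reduced mod $2$ cohomology below degree $2i$ is generated over the Steenrod algebra by the bottom class. So $O\an{i+1}\to O\an{i}$ is zero on this cohomology.

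Our map lifts to $O\an{c-1}$. There are at least $(c-e-3)/2\ge2e+8$ integers $i$ with $x/2\le i\le c-2$, and by Bott periodicity at least $e+3$ of them have $\pi_iO\neq0$. Factoring through minimal $(x{-}1)$-skeleta of these covers, we see that our element of $\pi_0(DX'\wedge\RP_q^\infty)$ has Adams filtration at least $e+3$. Here $DX'$ is the Spanier--Whitehead dual.

The cohomology of this spectrum is free over the exterior algebra on $Sq^1$, and vanishes below degree $q-x+1\ge-2e-2$. By Adams' vanishing theorem \cite{Ad}, filtration $s$ of the Adams spectral sequence is zero in stems below $(-2e-2)+2s-3$. For $s\ge e+3$ this includes the stem $0$.
\end{proof}

\section{Linked spheres in $S^N\times S^{r-1}$}

Let $r\ge3$ and $a=r-1$. A \emph{link datum} in $S^N$ consists of the following:
\begin{itemize}
\item a manifold $J$ of dimension $\ell=N-r\ge2$, and a double cover $\tilde J\to J$ with involution $\tau$ and associated line bundle $\lambda$;
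\item an embedding $\nu$ into $S^N$ of the disc bundle $D(r\lambda)$, which is the quotient of $\tilde J\times D^r$ by $(z,y)\sim(\tau z,-y)$;
\item a smooth map $\gamma\colon\tilde J\times S^a\to SO(r)$;
\item a compact codimension zero submanifold $P$ of the interior of $\tilde J$.
\end{itemize}
It determines an embedding
\begin{equation}\label{eq:link}
\tilde J\times S^a\times D^r\to S^N\times S^a,\qquad(z,x,w)\mapsto\bigl(\nu[z,\tfrac12x+\tfrac18\gamma(z,x)w],\,x\bigr).
\end{equation}
Over each point of $J$ we see tubes around the two linked spheres $y=\pm x/2$ in $D^r\times S^a$. Attaching along $P\times S^a\times D^r$, we form
$$V(P,\gamma)=(D^{N+1}\times S^a)\cup(P\times D^r\times D^r).$$
This has the homotopy type of the join $P*S^a\simeq\Sigma^rP$.

\begin{theorem}\label{thm:top}
A manifold $V$ as in Theorem \ref{thm:handle} is diffeomorphic to $V(P,\gamma)$ for a link datum with $J$ closed, $r=c-e-2$ and $N=m-r$.
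\end{theorem}

For the rest of this section put $t=e+2$, so that $c=r+t$, $r>t$ and $\ell=e+2t$. By the Freudenthal theorem $V\simeq X=\Sigma^rT$, where $T$ is a suspension whose cells, apart from a vertex, have dimensions $t,\dots,t+e$.

A \emph{thickening} of a simply connected finite complex $Y$ is an oriented manifold $U$ with simply connected boundary, together with a homotopy equivalence $Y\to U$. A map $f\colon Y\to W$ \emph{induces} $U$ if $U$ is a codimension zero submanifold of $W$ and $Y\to U\to W$ is homotopic to $f$.

\begin{lemma}[Wall, Hodgson]\label{lem:thick}
Let $p\ge6$ and $\dim Y\le p-3$.

(a) Every $(2\dim Y-p+1)$-connected map $Y\to W^p$ induces a thickening.

(b) Let $U_0,U_1$ be disjoint thickenings of $Y$ in the boundary of $Z^{p+1}$. If the two maps $Y\to Z$ are homotopic and $(2\dim Y-p+2)$-connected, then there is a diffeomorphism $U_0\to U_1$ which is compatible with the maps from $Y$ up to homotopy and reverses the boundary orientations.
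\end{lemma}

Part (a) is the embedding theorem of \cite{Wa}. Its relative form \cite{Ho} (see also \cite[Theorem 7.14]{Ao}), applied to $Y\times[0,1]$, gives a relative $h$-cobordism from $U_0$ to $U_1$ in $Z$. Its frontier can be taken smooth by the Cairns--Hirsch theorem, and (b) follows. For $Y=X$ and $p=m$ the connectivity needed is at most $e+2$, so both parts apply whenever the target is $(c{-}1)$-connected.

\subsection*{Parallelisable thickenings}

Choose a complex $E'$ with cells in dimensions $t,\dots,t+e$ which is stably $\Sigma^\ell DT$. Put $E=\Sigma^rE'$, which is stably $\Sigma^mDX$, and write $Q=\Omega^\infty\Sigma^\infty$. Since $m<3c-1$, the Snaith splitting \cite{Sn} gives
$$\pi_m^s(QE)=\pi^s_m(E)\oplus\pi_m^s(D_2E).$$
Let $W^m$ be closed and framed, and let $f\colon X\to W$ be a map. The stable map $X\to X_+\to W_+$ is dual to a map $f^!\colon W\to QE$. The reduced bordism class of $f^!$ has first component zero, because that component is dual to $X\to X_+\to S^0$. We call the second component $\theta(W,f)$.

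\begin{lemma}\label{lem:unique}
Suppose that $f_i\colon X\to W_i$ induces $U_i$ for $i=0,1$, and that $\theta(W_0,f_0)=\theta(W_1,f_1)$. Then $U_0$ and $U_1$ are diffeomorphic as oriented thickenings.
\end{lemma}

\begin{proof}
There is a framed bordism $Z\to QE$ between the maps $f_i^!$, possibly with further boundary components on which the map is constant. As $QE$ is $(c{-}1)$-connected, surgery in the interior makes $Z$ $(c{-}1)$-connected.

The map $Z_+\to E$ is dual to a stable map $X\to\Sigma^{-1}(Z/\del Z)$ with boundary $f_0-f_1$. So $f_0$ and $f_1$ are stably homotopic in $Z$. They are homotopic because $\dim X\le2c-2$, and Lemma \ref{lem:thick}(b) applies.
\end{proof}

\begin{lemma}\label{lem:par}
Every parallelisable $m$-dimensional thickening $U$ of $X$ has the form $V(P,1)$ with $P\simeq T$, for a link datum in which $\lambda$ is pulled back from $\RP^t$.
\end{lemma}

\begin{proof}
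The double of $U$ can be framed. By Lemma \ref{lem:unique} it suffices to realise each class $\theta\in\pi_m^s(D_2E)$ by a closed framed manifold containing some $V(P,1)$. Sign conventions change the realised class only by a fixed automorphism of this group, so we ignore them.

\emph{The link datum.} The Thom space of $\R^r\oplus r\lambda$ over $Y=(S^t\times E'\times E')/C_2$ is
$$\bigl(S^t_+\wedge(E\vee S^r)\wedge(E\vee S^r)\bigr)/C_2 .$$
Since $t\ge e$, the class $\theta$ lifts to the summand $(S^t_+\wedge E\wedge E)/C_2$. Represent the lift by a closed $\ell$-manifold $J\to Y$ with a stable framing of $TJ\oplus r\lambda$. As $2t\le\ell$, surgery makes $J\to Y$ $t$-connected. Then $\tilde J$ is $(t{-}1)$-connected.

Let $\varphi\colon\tilde J\to E'$ be the first of the two coordinate maps. Its reduced framed bordism class is obtained from the lift of $\theta$ by applying the transfer and projecting to $E\wedge S^r$, so it is zero. Hence $\varphi$ is dual to a stable map from $T$ into the summand $\tilde J$ of $\tilde J_+$. Since $\dim T\le2t-2$, this desuspends to a map $g\colon T\to\tilde J$. If $e\ge1$, then $g$ induces a thickening $P$ by Lemma \ref{lem:thick}(a).

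If $e=0$ then $\ell=4$, and we choose $J$ directly instead. Here $T$ and $E'$ are wedges of $2$-spheres and $\theta$ is a homology class. It is represented by a disjoint union of copies of $S^2\times S^2$ with trivial double cover, each mapped by a product of inclusions of wedge summands. The dual of $\varphi$ is carried by one factor sphere in each component of $\tilde J$. Make $\tilde J$ connected by $0$-surgeries on $J$. Tube together the spheres belonging to each summand of $T$, using a trivial sphere if there are none. Join the results by arcs and let $P$ be a regular neighbourhood.

In either case, by general position we may assume that $P$ lies over the union $J_0$ of the handles of $J$ of index at most $t+e$. The disc bundle $D(r\lambda)$ over $J_0$ is framed and has dimension $N>2(t+e)$. By immersion theory and general position it embeds in $S^N$ compatibly with the framing. This gives a link datum based on $J_0$. Put $U'=V(P,1)$.

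\emph{The closed manifold.} Formula (\ref{eq:link}), with $x\in D^r$, defines an immersion of $U'$ in $S^m=(D^{N+1}\times S^a)\cup(S^N\times D^r)$. Over $J_0$ use the coordinates $\xi_1=x/2+y$ and $\xi_2=x/2-y$, which $\tau$ interchanges. All double points lie in the interior of
$$\Omega=\bigl(\tilde J_0\times\{|\xi_1|\le\tfrac14\}\times\{|\xi_2|\le\tfrac14\}\bigr)/C_2,$$
and the preimage of $\Omega$ in $U'$ is $P\times\{|\xi_1|\le\frac14\}\times\{|\xi_2|\le\frac18\}$.

We remove the double points by a family version of Norman's trick \cite{No}. Writing $S^r=\R^r\cup\infty$, regard $\Omega$ also as a subset of the closed framed manifold $F=(\tilde J\times S^r\times S^r)/C_2$. The manifold $P\times S^r\times\{|\xi_2|\le\frac18\}$ is immersed in $F$, and the two immersions agree over $\Omega$.

Glue $S^m\times[0,1]$ to $F\times[1,2]$ along $\Omega\times\{1\}$. The result is a framed manifold whose boundary consists of $S^m$, $F$ and
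$$W=(S^m\setminus\operatorname{int}\Omega)\cup_{\del\Omega}(F\setminus\operatorname{int}\Omega).$$
In $W$ the remaining parts of the two immersions form an embedded copy of $U'$. Each disc $\{|\xi_1|\le\frac14\}$ has simply been replaced by its complement in $S^r$. Let $f\colon X\to U'\subset W$ be the resulting map.

\emph{The invariant.} Let $u\colon U'/\del U'\to QE$ be dual to $X\to U'_+$. After a homotopy, $u$ is independent of $\xi_1$ over $\Omega$. It then also defines a map on $P\times S^r\times\{|\xi_2|\le\frac18\}$. Summing these maps over the sheets of the two immersions, by the infinite loop structure, gives maps $S^m\to QE$ and $F\to QE$ which agree on $\Omega$. They extend over the bordism, and on $W$ they give $f^!$. The map on $S^m$ is null, as it is dual to the null map $X\to S^m$.

The map on $F$ is
$$[z,\xi_1,\xi_2]\mapsto u(z,\xi_2)+u(\tau z,\xi_1),$$
where $u$ now denotes the restriction to the cocore $\xi_1=0$, extended trivially to $\Sigma^r\tilde J_+$. Restriction to the cocore is dual to the collapse $U'_+\to\Sigma^rP_+$, and this collapse takes $X\to U'_+$ to the stable inclusion $\Sigma^rP\to\Sigma^rP_+$. Hence $u\colon\Sigma^r\tilde J_+\to QE$ is dual to $\Sigma^rg$, and so is homotopic to $\Sigma^r\varphi$.

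After this homotopy the map on $F$ factors through $(S^t\times E\times E)/C_2$. Its component in $D_2E$ factors through the collapse of $F$ onto the Thom space of $\R^r\oplus r\lambda$ over $J$. By the choice of $J$ this component is $\theta$. So $\theta(W,f)=\theta$, up to the signs we are ignoring.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:top}]
We first realise the tangent bundle. Let $P_1\subset\R^\ell$ be a thickening of $T$. If $e\ge1$ this exists by Lemma \ref{lem:thick}(a). If $e=0$ we use a boundary connected sum of copies of $S^2\times D^2$ instead. Regard $P_1$ as lying in one sheet of the trivial double cover of a slightly larger domain $J_1\subset\R^\ell\subset S^N$.

We saw above that $V(P_1,1)$ immerses in $S^m$. So for a map $\gamma$ which factors through $P_1\wedge S^a$, the stable tangent bundle of $V(P_1,\gamma)\simeq\Sigma(P_1\wedge S^a)$ has clutching function $\gamma$, up to sign. By the hypothesis on $TV$ we can choose $\gamma$ so that $V_0=V(P_1,\gamma)$ and $V$ have the same stable tangent bundle over $X$.

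Since $X$ is a double suspension, we can add and subtract maps out of $X$. Let $U$ be a thickening induced by $(1,-1)\colon X\to V\natural(-V_0)$. It is parallelisable, so $U=V(P,1)$ by Lemma \ref{lem:par}, for a datum based on some $J_0$.

Place the two link data in opposite hemispheres of $S^N$, and join $J_0$ to $J_1$ by a band. Join $P$ to $P_1$ inside one lift of the band, and extend $\gamma$ by the identity. Cutting along the equator gives
$$V(P\natural P_1,\gamma)\cong U\natural V_0 .$$
The sum $T\to P\natural P_1$ of the two inclusions induces a submanifold $P'\simeq T$, by Lemma \ref{lem:thick}(a), or by tubing spheres if $e=0$. Then $V(P',\gamma)$ is a thickening of $X$ induced by
$$(1,-1,1)\colon X\to V\natural(-V_0)\natural V_0 .$$
The target lies in the boundary of $Z=(V\times[0,1])\natural(V_0\times[0,1])$, disjointly from $V\times\{1\}$. In $Z$ the last two summands of this map cancel. Lemma \ref{lem:thick}(b) now gives $V(P',\gamma)\cong V$.

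It remains to replace $J_2=J_0\natural J_1$ by a closed manifold. As $\lambda$ comes from $\RP^t$ and $r>t$, the normal bundle $r\lambda$ has a nowhere zero section. Pushing along it embeds $J_2\times[0,1]$ in $S^N$. The smoothed boundary of this product is a closed manifold containing $J_2$, with normal bundle the pull-back of $r\lambda$. The double cover and $\gamma$ extend to it by projection, and $V(P',\gamma)$ is unchanged.
\end{proof}

\section{Metrics on the complement of the links}

We keep $a=r-1\ge2$, and write $ds_p^2$ for the unit round metric on $S^p$. Second fundamental forms of boundaries are taken with the outward normal, so that a Euclidean ball is strictly convex. An \emph{isotopy} of metrics is a smooth path of Ricci positive metrics.

\begin{lemma}[\cite{Pe}; \cite{BWW}, Theorems 2 and 10]\label{lem:glue}
Suppose that two Ricci positive manifolds are glued by an isometry of boundary components, and that the second fundamental forms have positive definite sum. Then the metric can be smoothed within positive Ricci curvature in an arbitrarily small neighbourhood of the join. The same holds fibrewise for bundles over a compact base.
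\end{lemma}

\begin{lemma}\label{lem:neck}
Let $k_u$, $u\in[0,1]$, be an isotopy on a closed manifold $L$, and let $\delta>0$. There is a Ricci positive metric on $[0,1]\times L$ whose inner boundary is $k_0$, with principal curvatures greater than $-\delta$, and whose outer boundary is strictly convex and homothetic to $k_1$. For a compact family of isotopies this can be done smoothly, with a common homothety factor.
\end{lemma}

\begin{proof}
Take $dx^2+\eps^2x\,k_{\chi(\mu\log x)}$ for $1\le x\le\exp(1/\mu)$, where $\chi\colon[0,1]\to[0,1]$ equals $0$ near $0$ and $1$ near $1$. The slices have shape operator $1/(2x)+O(\mu/x)$.

By (\ref{A:cyl}), the radial Ricci curvature is $(\frac14\dim L+O(\mu))/x^2$. The tangential ones are at least $C^{-1}/(\eps^2x)-C/x^2$, and the mixed ones are $O(\mu/(\eps x^{3/2}))$. So the Ricci tensor is positive definite when $\mu$ and $\eps$ are small. After scaling lengths by $1/\eps$, the inner principal curvatures are $-\eps/2$.
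\end{proof}

A \emph{weight} on $(W,g)$ is a positive function $f$, and we put
$$\Ric^f=\Ric-a\,\frac{\Hess f}{f}.$$
This is the Ricci tensor of $g+\eps^2f^2ds_a^2$ in the directions of $W$, for any $\eps>0$.

\begin{lemma}\label{lem:cone}
Suppose that $(W^{p+q},g,f)$ has $\Ric^f>0$. Let $K^p$ be a closed submanifold of the interior, with $q\ge3$ and with a flat metric connection on its normal bundle. For every small $\beta>0$ we can change $g$ and $f$ in an arbitrarily small punctured neighbourhood of $K$, keeping $\Ric^f>0$, so that near $K$
\begin{equation}\label{eq:end}
g=ds^2+\phi(s)^2ds_{q-1}^2+h(s)^2g_K,\qquad f=f(s).
\end{equation}
Here $\phi=s/(1+\beta)$, and $h$ and $f$ are constant multiples of $s^{-\beta}$ and $s^\alpha$, where $\alpha=(p+q-2)\beta/a$.
\end{lemma}

\begin{proof}
Let $\rho$ be the distance to $K$. We pass to the pair $(e^{2u}g,\,e^{-(p+q-2)u/a}f)$, where $u=u(\rho)$ and $u'=-b(\rho)/\rho$ with $b\ge0$. Since $\Delta\rho=(q-1)/\rho+O(1)$, formula (\ref{A:conf}) shows that $\Ric^f$ increases by at least
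\begin{equation}\label{eq:gain}
\rho^{-2}\bigl(\rho b'+b-C_0b^2-Cb\rho\bigr)g.
\end{equation}
Choose a tube radius $\rho_0\le1/(4C)$ and a constant $b_0\le1/(4C_0)$. Take $b\le b_0$ equal to $b_0$ near $0$, with $\rho b'\ge-b/4$ on $(0,\rho_0/2]$. Then (\ref{eq:gain}) is at least $bg/(4\rho^2)$ on that interval. We may take $b$ to be an arbitrarily small multiple of $\rho^{-1/4}$ near $\rho_0/2$. We can then cut it off on $[\rho_0/2,\rho_0]$, where the original positivity absorbs the error, and take $u=0$ beyond $\rho_0$.

Let $g_0=d\rho^2+\rho^2ds_{q-1}^2+g_K$ be the metric defined by the normal exponential map and the flat connection. It agrees with $g$ along $K$. Given $\eta>0$, choose a cut-off function $\chi(\rho)$ which equals $1$ near $0$, is supported where $b=b_0$ and $\rho<\eta$, and satisfies $|\rho\chi'|+|\rho^2\chi''|\le\eta$. Before making the conformal change, replace $g$ by $(1-\chi)g+\chi g_0$ and $\log f$ by $(1-\chi)\log f$. This alters each term of (\ref{A:conf}) by $O(\eta/\rho^2)$, so for small $\eta$ positivity is preserved.

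Near $K$ the metric is now a multiple of $\rho^{-2b_0}g_0$. In terms of arc length $s$ it has the stated form, with $\beta=b_0/(1-b_0)$.
\end{proof}

For a pair of the form (\ref{eq:end}), put $(u_1,u_2,u_3)=(s\phi'/\phi,\,sh'/h,\,sf'/f)$.

\begin{lemma}\label{lem:ends}
Let $\beta$ be small. For every sufficiently small $s_0$, the pair of Lemma \ref{lem:cone} can be altered for $s<s_0$, keeping the form (\ref{eq:end}) and $\Ric^f>0$, in either of the following ways.

(i) The functions $h$ and $f$ are unchanged, $1\le u_1<2$, and $\phi/s$ is a fixed function of $s/s_0$ which tends to $0$ as $s\to0$.

(ii) The manifold ends at some $s>0$ at which $u_1,u_2<0$, so that its boundary is strictly convex.
\end{lemma}

\begin{proof}
Put $(m_1,m_2,m_3)=(q-1,p,a)$ and $\sigma=\sum m_iu_i$, and let a dot denote $s\,d/ds$. By (\ref{A:warp}), $s^2\Ric^f$ is block diagonal with blocks
\begin{gather*}
\sum m_i(u_i-u_i^2-\dot u_i),\qquad (q-2)\frac{s^2}{\phi^2}+u_1(1-\sigma)-\dot u_1,\\
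u_2(1-\sigma)-\dot u_2+\frac{s^2}{h^2}\Ric_{g_K}.
\end{gather*}
The term containing $\Ric_{g_K}$ tends to zero with $s_0$, and we disregard it. At $u=(1,-\beta,\alpha)$ the three expressions are $(q-2)\beta+O(\beta^2)$, so they are positive. They remain positive if, as $s$ decreases, we raise $u_1$ slowly to $1+\eta$ for a small $\eta$. This proves (i).

For (ii), move $u$ along the polygonal path
$$(1+\eta,-\beta,\alpha),\quad(1,-\beta,\alpha),\quad(1,-\beta,\tfrac34),\quad(-\beta,-\beta,\tfrac34).$$
Since $a\ge2$ and $\beta$ is small, we have $\sum m_i(u_i-u_i^2)>0$ and $\sigma>1$ throughout. So the first and third expressions stay positive if the path is traversed over a long enough interval of $\log s$. Over that interval $\phi/s$ changes by a bounded factor. The second expression therefore stays positive if we first use (i) to make $\phi/s$ small enough.
\end{proof}

\begin{remark}\label{rem:nat}
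These constructions use only the given pair, the normal exponential map, the connection, and some constants and functions of one variable. The latter are chosen in terms of bounds on the data. The constructions therefore preserve local symmetries. They also apply to non-compact data, provided that local symmetries carry every point into a fixed compact set. Once the choices are made, the new metric does not depend on $f$.
\end{remark}

Now let $J\subset S^N$ be the closed manifold of a link datum, with its induced metric $g_J$.

\begin{proposition}\label{prop:outer}
There is a $\beta>0$ such that for every small $\delta>0$ and all sufficiently large $\Lambda$, the manifold $(S^N\setminus\operatorname{int}D(r\lambda))\times S^a$ has a Ricci positive metric of the following kind. The boundary metric is $ds_a^2+ds_a^2+\Lambda^2g_J$, formed with the flat connection. The principal curvatures are greater than $-2\delta$ along the spheres, and equal to $\beta\delta$ along $J$.
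\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:ends}(i) to $J$ in the round sphere, starting from the weight $1$. Stop at the point $s_1$ where $\phi/s=\delta$. Put $\eps=\phi(s_1)/f(s_1)$ and take the metric $g+\eps^2f^2ds_a^2$. As $s_0\to0$ we have $\eps\to0$ and $\Lambda=h(s_1)/\phi(s_1)\to\infty$.

Since $\alpha<1$, we have $\eps f\le\delta s$ for $s\ge s_1$. The Ricci curvature along $S^a$ is $(a-1)/(\eps f)^2+O(s^{-2})$ on the end, and $(a-1)/(\eps f)^2+O(1)$ elsewhere. So it is positive. After scaling lengths by $1/\phi(s_1)$, the principal curvatures are $-u_1\delta$, $-\alpha\delta$ and $\beta\delta$.
\end{proof}

Next we treat a single pair of linked spheres. Let $Y$ be the complement in $D^r\times S^a$ of the two tubes $|y\mp x/2|<1/8$, with the involution $(y,x)\mapsto(-y,x)$. We regard each boundary component as a trivial sphere bundle over the $x$-sphere. By a \emph{connection metric} on it we mean one given by round metrics on base and fibre and an $O(r)$-connection. Any two Ricci positive connection metrics are isotopic: shrink the fibres and interpolate linearly between the connections \cite[9.70]{Be}. This works smoothly in compact families.

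\begin{proposition}\label{prop:hopf}
There is a Ricci positive connection metric $g_1$ such that for every $\delta>0$, the manifold $Y$ has an invariant Ricci positive metric of the following kind. Both inner boundaries carry $g_1$ and have principal curvatures greater than $-\delta$. The outer boundary is strictly convex, and its metric is invariantly isotopic to $ds_a^2+ds_a^2$.
\end{proposition}

\begin{proof}
The splitting $\R^r=\R x\oplus T_xS^a$ makes $Y$ a bundle over $S^a$ with structure group $O(a)$, associated to $TS^a$. Its fibre is $D^r$ with two balls removed, centred at opposite points of the axis. We shall use the Levi-Civita connection, and make the $O(a)$-orbits so small that its curvature does no harm. Fix a small constant $c_0>0$, depending only on $a$.

\emph{The fibre.} Identify $D^r$ with a ball of radius $\pi/4$ in the unit sphere. Give it the weight $1+\mu\rho^2$, where $\rho$ is the radius and $\mu>0$ is small. Apply Lemma \ref{lem:ends}(i) at the two centres. For small $\eps$ let $s_1$ be the point where $\phi=c_0\eps f$. Then $\phi(s_1)/s_1\to0$ as $\eps\to0$. Write $F=\eps f$.

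For $s<s_1$, replace $\phi$ and $F$ by the multiples of $\sin(\frac\pi4+2(s-s_1)/s_1)$ which take the same values at $s_1$. They are positive down to some $s_2$, and their slopes are small. Both corners at $s_1$ are concave, since $u_1,u_3<2$. Smoothing them over a short interval keeps $\Ric^F>0$. Indeed the radial term only gains from the corners, and the spherical term is dominated by $(a-1)/\phi^2$. In the same way, for $\eps$ small the Ricci curvature of $g+F^2ds_a^2$ along $S^a$ is at least $(a-1)/(2F^2)$. Fix such an $\eps$.

\emph{Shrinking the orbits.} Write $g=g_Q+R^2ds_{a-1}^2$, where $Q$ is the orbit surface. Given $\vartheta_0\in(\frac12,1)$, choose a non-increasing smooth function $\vartheta(x)$ which equals $1$ for $x\le1$ and $\vartheta_0$ for large $x$. Define $G$ by $G(x)=x$ for $x\le1$ and $xG'/G=\vartheta$. Then $G$ is concave and $G(x)/x\to0$ as $x\to\infty$.

Replace $R$ by $R_\zeta=\zeta G(R/\zeta)\le R$. This leaves the metric unchanged near the axis. With $\vartheta$ evaluated at $R/\zeta$, we have
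$$\frac{\nabla R_\zeta}{R_\zeta}=\vartheta\frac{\nabla R}{R},\quad
-\frac{\Hess R_\zeta}{R_\zeta}\ge-\vartheta\frac{\Hess R}{R},\quad
\frac{1-|\nabla R_\zeta|^2}{R_\zeta^2}\ge\vartheta\frac{1-|\nabla R|^2}{R^2}.$$
By (\ref{A:warp}), the new $\Ric^F$ along the orbits is at least $\vartheta$ times the old one. On $Q$ it is at least
\begin{equation}\label{eq:Q}
\Ric_Q-a\frac{\Hess F}{F}-\vartheta(a-1)\frac{\Hess R}{R}.
\end{equation}
Where $\phi$ and $F$ are sine functions, the eigenvalues of (\ref{eq:Q}) are
$$-(1+\vartheta(a-1))\frac{\phi''}{\phi}-a\frac{F''}{F},\qquad
-\frac{\phi''}{\phi}-a\frac{\phi'F'}{\phi F}+\vartheta(a-1)\frac{1-\phi'^2}{\phi^2},$$
and these are positive. The rest of the fibre is compact, and $\Hess R/R$ is bounded there. So (\ref{eq:Q}) is positive there too if $\vartheta_0$ is close to $1$. The estimate along $S^a$ is unaffected, since one of its small error terms is merely multiplied by $\vartheta$.

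Now choose $\zeta$ so small that $R_\zeta\le c_0F$ everywhere. In the sine region this is automatic. Cut off the two ends at a point close to $s_2$, where $\phi<\zeta$.

\emph{Twisting.} Form the submersion metric on $Y$ with these data and the Levi-Civita connection. By (\ref{A:twist}), the only loss of Ricci curvature is along $S^a$, and it is at most $Cc_0^2/F^2$. For small $c_0$ the metric is therefore Ricci positive.

On the inner boundaries we have a connection metric whose radii are in the fixed ratio $c_0$, and it is Ricci positive for the same reason. Rescale so that $F=1$ there, and call this metric $g_1$. The principal curvatures are then $-F'$, which tends to zero with $\eps$.

The outer boundary is strictly convex, because the metric of $Q$ and the functions $R_\zeta$ and $F$ all expand outwards. Its fibre is a rotationally symmetric sphere with strictly concave profile $R_\zeta\le c_0F$. Enlarge the constant $F$, and then interpolate linearly between this profile and the round one. By (\ref{A:warp}) and (\ref{A:twist}) this is an isotopy. It ends at a connection metric, which is isotopic to the product. Every step is invariant under $y\mapsto-y$.
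\end{proof}

\section{Surgery on families of links}

The aim of this section is to prove the following.

\begin{theorem}\label{thm:surgery}
For every link datum with $J$ closed, $\del V(P,\gamma)$ has a metric of positive Ricci curvature.
\end{theorem}

We first show that a strictly convex boundary allows small spheres to be filled in.

\begin{lemma}\label{lem:fill}
Suppose that $(W,g,f)$ has $\Ric^f>0$, and that $B$ is a union of strictly convex boundary components. For small $\eps$, the manifold $(W\times S^a)\cup(B\times D^r)$ has a Ricci positive metric which equals $g+\eps^2f^2ds_a^2$ on $W\times S^a$ away from $B$. The bound on $\eps$ depends only on the dimensions, on positive lower bounds for $f$ and for the convexity of $B$, and on local $C^2$ bounds for the data on $W$ and $B$.
\end{lemma}

\begin{proof}
Let $g_D$ be the metric of a strictly convex spherical cap with boundary $ds_a^2$. Choose a function $\psi$ on the cap which vanishes on the boundary and has $\Delta\psi<0$. Scale it so that $|\nabla\psi|/f$ is less than the principal curvatures of $B$. On $B\times D^r$ take the metric $(1+\eps\psi)^2g|_B+\eps^2f^2g_D$.

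By (\ref{A:double}), the Ricci curvatures are $-\Delta\psi/(\eps f^2)+O(1)$ along $B$ and at least $C^{-1}\eps^{-2}$ along $D^r$. The mixed terms are $O(1)$. So this metric is Ricci positive, as is $g+\eps^2f^2ds_a^2$. The second fundamental forms have positive sum along $B$ by the choice of $\psi$. Along $S^a$ the cap contributes a positive term of order $1/\eps$. Now apply Lemma \ref{lem:glue}.
\end{proof}

Let $\mathcal N$ be a regular neighbourhood of $P\times\{0\}$ in $\tilde J\times D^r$. The manifold $\del V(P,\gamma)$ is obtained from $S^N\times S^a$ by replacing the image of (\ref{eq:link}) with
$$C(P)=\bigl(((\tilde J\times D^r)\setminus\operatorname{int}\mathcal N)\times S^a\bigr)\cup(\del\mathcal N\times D^r).$$
In the next result it is essential that $g_0$ and $\kappa$ do not depend on $\eta$ or $\Lambda$.

\begin{proposition}\label{prop:cap}
There are a product $g_0$ of round metrics on $S^a\times S^a$ and a constant $\kappa>0$ with the following property. For every $\eta>0$ and all sufficiently large $\Lambda$, the manifold $C(P)$ has a Ricci positive metric with boundary metric $g_0+\Lambda^2g_J$. Its principal curvatures are at least $\kappa$ along the spheres, and greater than $-\eta$ along $\tilde J$.
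\end{proposition}

\begin{proof}
\emph{A flat model.} Let $(D^r,g_D)$ be a ball of radius $\pi/4$ in the unit sphere, with radial coordinate $\rho$. On $\R^\ell\times D^r$ take
$$g=(1-\mu'\rho^2)^2g_{\R^\ell}+g_D,\qquad f=1+\mu\rho^2.$$
By (\ref{A:warp}), $\Ric^f>0$ for all small $\mu,\mu'>0$. Fix $\mu$, and put $\zeta=1/(2\ell)$. Fix $\kappa<\mu/2$, small in terms of the dimensions. Then fix $\mu'$ with $2\mu'<\kappa\zeta/(1+\zeta)$.

Let $v$ be the last coordinate of $\R^\ell$, and let $\mathcal H=\{v\ge0\}\times\{0\}$. We remove a neighbourhood of $\mathcal H$ in two stages, using Remark \ref{rem:nat}.

First apply Lemma \ref{lem:ends}(ii) to $\del\mathcal H$, which has codimension $r+1$. The functions $\phi$ and $h$ increase towards the new boundary. Bend both of them down over a very short interval, so that they end as parabolas with their maxima on the boundary. Their first derivatives stay bounded while their second derivatives become very negative, so $\Ric^f$ stays positive. The boundary is now totally geodesic, and the metric doubles smoothly across it.

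What remains of $\mathcal H$ is a component of the fixed set of $O(r)$. It doubles to a smooth submanifold of codimension $r$. Apply Lemma \ref{lem:ends}(ii) to this submanifold. The curvature estimates are pointwise, so the weight is needed only on our half of the double. The new metric is still symmetric under the reflection. We obtain a strictly convex face which meets the totally geodesic face at right angles.

A $C^2$-small conformal change makes the totally geodesic face strictly convex as well. We then round the corner, by taking a regularised maximum of convex defining functions. Both operations can be performed where $v$ is bounded, and invariantly under the isometries of $\R^{\ell-1}$. The result is a pair with $\Ric^f>0$ and strictly convex inner boundary, on the complement of a regular neighbourhood of $\mathcal H$. It is unchanged near $\R^\ell\times\del D^r$.

\emph{Transfer to $\tilde J$.} By symmetry, the model is a warped product with fibre $\R^{\ell-1}$. Where $|v|$ is large it is a warped product with fibre an open part of $\R^\ell$. On $(\tilde J,\Lambda^2g_J)$, let $v$ be the signed distance to $\del P$, positive in $P$. Where $|v|$ is large, replace $g_{\R^\ell}$ in the model by $\Lambda^2g_J$. Elsewhere replace $g_{\R^{\ell-1}}$ by the metric which $\Lambda^2g_J$ induces on the level sets of $v$. The two prescriptions agree on their overlap.

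As $\Lambda\to\infty$, the resulting pairs converge locally smoothly to the model, uniformly in the base point. So Lemma \ref{lem:fill} applies for all large $\Lambda$ with one fixed $\eps$. This gives a Ricci positive metric on $C(P)$. Let $g_0$ be the product metric on the spheres of its boundary. We may assume that $\Ric_{g_0}\ge g_0$. The principal curvatures are at least $\mu$ along the spheres, and at least $-2\mu'$ along $\tilde J$.

\emph{A collar.} Attach the collar
$$\kappa^{-2}dx^2+R(x)^2g_0+h(x)^2\Lambda^2g_J,\qquad1\le x\le x_1.$$
Here $R=x+\log x$, and $h$ is the multiple of $1+\zeta/x$ which matches the boundary metric. We have $x\le R\le2x$ and $xR'/R\ge2/3$. Neglecting the curvature of $\Lambda^2g_J$, formula (\ref{A:warp}) bounds the Ricci curvatures from below by
$$\kappa^2\,\frac{a-2\ell\zeta}{x^3},\qquad\frac{1-C\kappa^2}{R^2},\qquad\frac{\kappa^2\zeta}{x^3+\zeta x^2}\Bigl(\frac{4a}{3}-2-\ell\zeta\Bigr)$$
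in the radial, spherical and $\tilde J$ directions respectively. The constant $C$ depends only on the dimensions, so all three are positive.

At $x=1$ the collar has principal curvatures $-2\kappa$ and $\kappa\zeta/(1+\zeta)$, so Lemma \ref{lem:glue} applies. Scale lengths by $1/R(x_1)$. At $x_1$ the principal curvatures become $\kappa R'>\kappa$ along the spheres and $\kappa Rh'/h=O(1/x_1)$ along $\tilde J$. Given $\eta$, choose $x_1$ large, and then take $\Lambda$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surgery}]
The manifold $\del V(P,\gamma)$ is the union of three pieces: $C(P)$, the bundle $\mathcal Y=(\tilde J\times Y)/C_2$ over $J$, and the outer piece of Proposition \ref{prop:outer}. We make our choices from the inside outwards, beginning with $g_0$ and $\kappa$ from Proposition \ref{prop:cap}.

For $z\in\tilde J$, the gluing map $(x,w)\mapsto(x,\gamma(z,x)w)$ pulls $g_1$ back to a connection metric. This is isotopic to $g_0$, smoothly in $z$. Lemma \ref{lem:neck} gives a family of necks with inner boundary $g_0$ and inner principal curvatures greater than $-\kappa/2$.

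Their outer boundaries are uniformly strictly convex. So after scaling they can be glued to the fibres of $\mathcal Y$, provided that $\delta$ in Proposition \ref{prop:hopf} is small enough. At the outer boundary attach a further, invariant, neck which ends in $ds_a^2+ds_a^2$.

By the fibrewise form of Lemma \ref{lem:glue} we obtain Ricci positive metrics $g_Y$ on the fibres of $\mathcal Y$. Their outer boundaries are $ds_a^2+ds_a^2$, with principal curvatures at least some $\kappa'>0$. Their inner boundaries are $b^2g_0$ for a constant $b$, with principal curvatures greater than $-\kappa/(2b)$. Now fix $\delta<\kappa'/4$ in Proposition \ref{prop:outer}.

On each fibre solve $\Delta\psi=-1$, with $\psi=0$ on the outer boundary and $\psi=C_1$ on the inner boundaries. For a large constant $C_1$, the Hopf lemma shows that the outward derivative of $\psi$ on the inner boundaries is positive. Put $h=1+\omega\psi$. For small $\omega>0$ every metric $g_Y+h^2g_{\R^\ell}$ is Ricci positive, by (\ref{A:warp}). Its principal curvatures along $\R^\ell$ are greater than $-\beta\delta/2$ on the outer boundary, and at least some $\eta_0>0$ on the inner ones. Fix such an $\omega$, and take $\eta=b\eta_0/2$ in Proposition \ref{prop:cap}.

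Choose a horizontal distribution on $\mathcal Y$ which near the boundary agrees with the flat distributions of the two adjacent pieces. Give $\mathcal Y$ the metric $g_Y+\Lambda^2h^2g_J$. As $\Lambda\to\infty$ this converges locally smoothly, and uniformly, to the metrics $g_Y+h^2g_{\R^\ell}$. So it is Ricci positive for large $\Lambda$.

Its outer boundary is isometric to that of Proposition \ref{prop:outer}. Its inner boundary is isometric to that of $C(P)$, taken with parameter $\Lambda(1+\omega C_1)/b$ and scaled by $b$. By our choices, the second fundamental forms have positive definite sum at both joins when $\Lambda$ is large. Lemma \ref{lem:glue} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:handle}]
Combine Theorems \ref{thm:top} and \ref{thm:surgery}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:CW}]
By \cite[Theorem 7.1]{CW1}, some $M\sharp\Sigma$ bounds a disc with $(2j{+}1)$-handles attached. So $e=0$ and $c=2j+1\ge5$. We need $\pi_{2j}O(2j-1)\to\pi_{2j}O$ to be onto. The target is zero unless $4$ divides $j$. In that case $Sq^2$ is non-zero on the bottom class of $\RP_{2j-1}^\infty$, and so $\pi_{2j}(O/O(2j-1))=\pi_{2j}\RP_{2j-1}^\infty=0$. Thus Theorem \ref{thm:handle} applies.
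\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bdry}]
Let $V$ be a $k$-connected coboundary, and put $m=n+1$ and $c=k+1$. By duality $H^i(V)=0$ for $i>m-c$. By \cite{Sm}, $V$ is a disc with handles of indices between $c$ and $m-c$ attached. If $m<2c$ then $M$ is a standard sphere. Otherwise the inequality $11k\ge5n+13$ says that $c\ge5e+19$, and Lemma \ref{lem:rank} shows that Theorem \ref{thm:handle} applies. (The statement is intended for $n\ge5$, as is needed for \cite{Sm}.)
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The manifold $M$ defines a class in $\pi_{4j+1}MO\an{2j-d}$. By Proposition \ref{prop:bordism}, its image in $\pi_{4j+1}MO\an{2j-D}$ is represented by a framed manifold. As the dimension is odd, we may take this to be a homotopy sphere $-\Sigma$ \cite{KM}. So $M\sharp\Sigma$ bounds a $BO\an{2j-D}$-manifold. Surgery below the middle dimension makes this coboundary $k$-connected, where $k=2j-D-1$. Since $D$ does not depend on $j$, we have $11k\ge5(4j+1)+13$ for all large $j$. Theorem \ref{thm:bdry} now gives the metric.
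\end{proof}

\appendix
\section{Appendix}

We record the curvature formulas used above.

For a metric $dx^2+g_x$ whose slices have shape operator $S$, and for $X$ tangent to a slice,
\begin{equation}\label{A:cyl}
\begin{gathered}
\Ric(\del_x,\del_x)=-\operatorname{tr}S'-\operatorname{tr}S^2,\qquad
\Ric(\del_x,X)=(\operatorname{div}S-d\operatorname{tr}S)(X),\\
\Ric(X,X)=\Ric_{g_x}(X,X)-g_x\bigl((S'+(\operatorname{tr}S)S)X,X\bigr).
\end{gathered}
\end{equation}

Consider $g_Q+\sum f_i^2g_i$, where the $f_i$ are functions on $Q$ and $g_i$ has dimension $m_i$. Iterating \cite[9.106]{Be} shows that the Ricci tensor is block diagonal. For a $g_i$-unit vector $X$,
\begin{equation}\label{A:warp}
\begin{gathered}
\Ric|_{TQ}=\Ric_Q-\sum m_i\frac{\Hess f_i}{f_i},\\
\Ric\Bigl(\frac X{f_i},\frac X{f_i}\Bigr)=\frac{\Ric_{g_i}(X,X)-(m_i-1)|\nabla f_i|^2}{f_i^2}-\frac{\Delta f_i}{f_i}-\sum_{l\ne i}m_l\frac{\an{\nabla f_i,\nabla f_l}}{f_if_l}.
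\end{gathered}
\end{equation}

Suppose that in $g_Q+F^2ds_a^2+R^2ds_{a-1}^2$ we replace $S^a\times S^{a-1}$ by the unit tangent bundle of $S^a$, with the Levi-Civita connection. The curvature of this connection is parallel and vanishes on vectors tangent to $Q$. The submersion formulas in the Appendix of \cite{CW2} therefore give no mixed terms, and show that the Ricci curvatures of unit vectors change by
\begin{equation}\label{A:twist}
0\ \text{ along }Q,\qquad\ge0\ \text{ along }S^{a-1},\qquad\ge-CR^2/F^4\ \text{ along }S^a,
\end{equation}
where $C$ depends only on $a$.

Consider $A^2g_1+B^2g_2$ on a product of manifolds of dimensions $n_1$ and $n_2$, where $A$ is a function on the second factor and $B$ is a function on the first. For $X$ and $U$ tangent to the first and second factors,
\begin{equation}\label{A:double}
\begin{gathered}
\Ric(X,X)=\Ric_{g_1}(X,X)-n_2\frac{\Hess B(X,X)}{B}-\frac{A\Delta A+(n_1-1)|\nabla A|^2}{B^2}g_1(X,X),\\
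\Ric(X,U)=(n_1+n_2-2)\,X(\log B)\,U(\log A).
\end{gathered}
\end{equation}
The formula for $\Ric(U,U)$ is symmetrical. Derivatives are taken with respect to $g_1$ and $g_2$.

Finally, let $W$ have dimension $n'\ge3$, and put $w=\log f$, so that $\Ric^f=\Ric-a(\Hess w+dw^2)$. Under the change $\tilde g=e^{2u}g$ we have \cite[1.159]{Be}
\begin{gather*}
\widetilde\Ric=\Ric-(n'-2)(\Hess u-du^2)-\bigl(\Delta u+(n'-2)|du|^2\bigr)g,\\
\widetilde\Hess\,\tilde w=\Hess\tilde w-du\otimes d\tilde w-d\tilde w\otimes du+\an{du,d\tilde w}g.
\end{gather*}
If $\tilde w=w-(n'-2)u/a$, the Hessians of $u$ cancel. With $C_0=(n'-2)+(n'-2)^2/a$ we obtain
\begin{equation}\label{A:conf}
\widetilde\Ric{}^{\tilde f}=\Ric^f-\bigl(\Delta u+a\an{du,dw}\bigr)g-C_0\,du^2+(a+n'-2)(du\otimes dw+dw\otimes du).
\end{equation}

\begin{thebibliography}{BWW}
\small
\bibitem[Ad]{Ad} J.~F.~Adams, \emph{A periodicity theorem in homological algebra}, Proc. Cambridge Philos. Soc. 62 (1966).
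\bibitem[AHS]{AHS} J.~F.~Adams, A.~S.~Harris, R.~M.~Switzer, \emph{Hopf algebras of cooperations for real and complex $K$-theory}, Proc. London Math. Soc. 23 (1971).
\bibitem[AK]{AK} S.~Ahearn, N.~Kuhn, \emph{Product and other fine structure in polynomial resolutions of mapping spaces}, Algebr. Geom. Topol. 2 (2002).
\bibitem[Ao]{Ao} M.~Aouina, \emph{The moduli space of thickenings}, arXiv:math/0702500.
\bibitem[BM]{BM} M.~G.~Barratt, M.~E.~Mahowald, \emph{The metastable homotopy of $O(n)$}, Bull. Amer. Math. Soc. 70 (1964).
\bibitem[Be]{Be} A.~L.~Besse, \emph{Einstein manifolds}, Springer, 1987.
\bibitem[BWW]{BWW} B.~Botvinnik, M.~Walsh, D.~J.~Wraith, \emph{Homotopy groups of the observer moduli space of Ricci positive metrics}, Geom. Topol. 23 (2019).
\bibitem[BNS]{BNS} E.~Bru\`e, A.~Naber, D.~Semola, \emph{Fundamental groups and the Milnor conjecture}, Ann. of Math. 201 (2025).
\bibitem[Bu]{Bu} B.~L.~Burdick, \emph{Metrics of positive Ricci curvature on the connected sums of products with arbitrarily many spheres}, Ann. Global Anal. Geom. 58 (2020).
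\bibitem[BHS]{BHS} R.~Burklund, J.~Hahn, A.~Senger, \emph{On the boundaries of highly connected, almost closed manifolds}, Acta Math. 231 (2023).
\bibitem[CW1]{CW1} D.~Crowley, D.~J.~Wraith, \emph{Positive Ricci curvature on highly connected manifolds}, J. Differential Geom. 106 (2017), arXiv:1404.7446.
\bibitem[CW2]{CW2} D.~Crowley, D.~J.~Wraith, \emph{Intermediate curvatures and highly connected manifolds}, arXiv:1704.07057.
\bibitem[Hi]{Hi} N.~Hitchin, \emph{Harmonic spinors}, Adv. Math. 14 (1974).
\bibitem[Ho]{Ho} J.~P.~E.~Hodgson, \emph{Obstructions to concordance for thickenings}, Invent. Math. 5 (1968).
\bibitem[HNW]{HNW} E.~Hupp, A.~Naber, K.-H.~Wang, \emph{Lower Ricci curvature and nonexistence of manifold structure}, Geom. Topol. 29 (2025).
\bibitem[KM]{KM} M.~Kervaire, J.~Milnor, \emph{Groups of homotopy spheres I}, Ann. of Math. 77 (1963).
\bibitem[Lo]{Lo} J.~Lott, \emph{Some geometric properties of the Bakry--\'Emery--Ricci tensor}, Comment. Math. Helv. 78 (2003).
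\bibitem[No]{No} R.~A.~Norman, \emph{Dehn's lemma for certain $4$-manifolds}, Invent. Math. 7 (1969).
\bibitem[Pe]{Pe} G.~Perelman, \emph{Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers}, in Comparison Geometry, MSRI Publ. 30 (1997).
\bibitem[Re]{Re} P.~Reiser, \emph{Generalized surgery on Riemannian manifolds of positive Ricci curvature}, arXiv:2103.05517.
\bibitem[RT]{RT} P.~Reiser, F.~Tripaldi, \emph{Surgery and positive Bakry--\'Emery Ricci curvature}, arXiv:2410.18859.
\bibitem[SY]{SY} J.-P.~Sha, D.~Yang, \emph{Positive Ricci curvature on the connected sums of $S^n\times S^m$}, J. Differential Geom. 33 (1991).
\bibitem[Sm]{Sm} S.~Smale, \emph{On the structure of manifolds}, Amer. J. Math. 84 (1962).
\bibitem[Sn]{Sn} V.~Snaith, \emph{A stable decomposition of $\Omega^nS^nX$}, J. London Math. Soc. 7 (1974).
\bibitem[St]{St} S.~Stolz, \emph{Hochzusammenh\"angende Mannigfaltigkeiten und ihre R\"ander}, Lecture Notes in Math. 1116, Springer, 1985.
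\bibitem[Sg]{Sg} R.~E.~Stong, \emph{Determination of $H^*(BO(k,\dots,\infty),Z_2)$ and $H^*(BU(k,\dots,\infty),Z_2)$}, Trans. Amer. Math. Soc. 107 (1963).
\bibitem[Wa]{Wa} C.~T.~C.~Wall, \emph{Classification problems in differential topology IV. Thickenings}, Topology 5 (1966).
\bibitem[Wr]{Wr} D.~J.~Wraith, \emph{Surgery on Ricci positive manifolds}, J. Reine Angew. Math. 501 (1998).
\end{thebibliography}

\end{document}
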